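\documentclass[10pt,leqno]{amsart}

\usepackage{amsmath,amsfonts,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{question}{Question}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\def\l{\lambda}
\def\Ric{\operatorname{Ric}}
\def\Rm{\operatorname{Rm}}
\def\tr{\operatorname{tr}}
\def\dv{\operatorname{div}}
\def\db{\bar\partial}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}

\numberwithin{equation}{section}

\begin{document}

\title[Sharp K\"ahlerity criteria]{Sharp K\"ahlerity criteria for Einstein four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Li and Zhang, the bound $\l_2\geq-\frac{S}{12}$ on the middle eigenvalue of $W^+$ forces a closed oriented Einstein four-manifold to be anti-self-dual or locally K\"ahler. We replace this bound by sharp integral inequalities. For instance, $\det W^+\leq0$ implies $\int|W^+|^2\leq\int\frac{S^2}{24}$, with equality only in the locally K\"ahler case. We then construct closed non-K\"ahler Einstein four-manifolds with $S<0$ on which the eigenvalues of $W^+$ are everywhere arbitrarily close to their K\"ahler values. Thus the constant $\frac1{12}$ is optimal for $S<0$, and Wu's criterion $\det W^+>0$ has no negative counterpart.
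\end{abstract}

\maketitle

\section{Introduction}

This paper addresses the following question.
\begin{question}\label{question}
How much must be known about the eigenvalues of the self-dual Weyl tensor of a closed Einstein four-manifold in order to conclude that it is K\"ahler?
\end{question}

Let $(M^4,g)$ be connected and oriented. We write $S$ for the scalar curvature and $\l_1\leq\l_2\leq\l_3$ for the eigenvalues of the trace-free operator $W^+:\Lambda^+\to\Lambda^+$, and we set $|W^+|^2=\l_1^2+\l_2^2+\l_3^2$. Then $|W^+|^2\geq6\l_2^2$, and $\det W^+$ has the sign of $-\l_2$. On a K\"ahler surface with its complex orientation, the eigenvalues are $\frac S6,-\frac S{12},-\frac S{12}$.

The first answers are due to Derdzi\'nski \cite{Der83} and to Micallef and Wang \cite{MW93}. Li and Zhang \cite[Theorem 1.1]{LZ22} proved that a closed oriented Einstein four-manifold with $W^+\not\equiv0$ and
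\begin{equation}\label{LZ}
\l_2\geq-\tfrac S{12}
\end{equation}
everywhere is K\"ahler up to a double cover. For metrics of positive type, open conditions are also known. Wu \cite{Wu21} showed that $\det W^+>0$ makes the metric conformally K\"ahler up to a double cover. LeBrun \cite{LeB21} weakened this hypothesis, and Catino and Dameno \cite{CD26} recently reduced it to $\l_2<\l_3$. These open conditions force $S>0$. They say nothing about negative K\"ahler-Einstein metrics, which have $\l_1<\l_2=\l_3$.

Our first result turns \eqref{LZ} into integral conditions. Put $\l_2^-=\max\{-\l_2,0\}$.

\begin{theorem}\label{main1}
Let $(M^4,g)$ be a closed oriented Einstein four-manifold with $W^+\not\equiv0$.
\begin{enumerate}
\item If $S>0$, then $\int_M(\l_2^-)^2\geq\int_M\frac{S^2}{144}$.
\item If $\det W^+\leq0$ everywhere, then $S<0$ and $\int_M|W^+|^2\leq\int_M\frac{S^2}{24}$.
\item If $\l_1<\l_2$ everywhere, then $S<0$ and $\int_M\l_1\geq\int_M\frac S6$.
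\end{enumerate}
In each case, equality holds if and only if $(M,g)$ or a double Riemannian cover is K\"ahler-Einstein, compatibly with the orientation.
\end{theorem}

This extends the theorem of Li and Zhang. If $S>0$, then \eqref{LZ} forces equality in (1). If $S\leq0$, then \eqref{LZ} gives $\det W^+\leq0$ and $|W^+|^2\geq\frac{S^2}{24}$ pointwise, which forces equality in (2). Part (1) also sharpens the inequality $\int|W^+|^2\geq\int\frac{S^2}{24}$ of Gursky and LeBrun \cite{GL99}. Part (2) yields the Miyaoka-Yau inequality, which LeBrun \cite{LeB95} obtained for Einstein metrics under a Seiberg-Witten hypothesis.

\begin{corollary}\label{MY}
A closed oriented Einstein four-manifold with $\det W^+\leq0$ satisfies $\chi\geq3\tau$. If equality holds, then it is flat or locally complex hyperbolic.
\end{corollary}

In view of \cite{Wu21} and \cite{CD26}, one would hope that $\det W^+<0$, or even $\l_1<\l_2$, implies K\"ahlerity with no integral condition at all. Our main result shows that this is false, and that no pinching of the eigenvalues around their K\"ahler values can repair it.

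\begin{theorem}\label{main2}
For every $\varepsilon>0$ there is a closed oriented four-manifold $(M^4,g)$ with $\Ric=-g$ such that
\begin{equation*}
|\l_1-\tfrac S6|+|\l_2+\tfrac S{12}|+|\l_3+\tfrac S{12}|<\varepsilon\ \text{ on }M,\qquad 0<\int_M\left(\tfrac{S^2}{24}-|W^+|^2\right)<\varepsilon,
\end{equation*}
and such that no Riemannian cover of $(M,g)$ is K\"ahler, for either orientation.
\end{theorem}

\begin{corollary}\label{sharp}
For every $c<\frac1{12}$ there is a closed oriented Einstein four-manifold with $S<0$, $\det W^+<0$ and $\l_2>-cS$ everywhere, which has no K\"ahler cover. In particular, the constant in \eqref{LZ} is optimal when $S<0$.
\end{corollary}

\begin{remark}
These metrics are not conformally K\"ahler either, since a closed Hermitian Einstein four-manifold with $S<0$ is K\"ahler \cite{LeB12}. Our examples have infinite fundamental group. We do not know whether simply connected ones exist.
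\end{remark}

The inequality in Theorem \ref{main1}(2) requires neither the Einstein equation nor constant scalar curvature.

\begin{theorem}\label{main3}
Let $(M^4,g)$ be a closed oriented four-manifold with $\delta W^+=0$ and $\det W^+\leq0$. Then $\int_M|W^+|^2\leq\int_M\frac{S^2}{24}$. Equality holds if and only if $g$ is scalar-flat and anti-self-dual, or is, up to a double cover, an orientation-compatible K\"ahler metric of constant negative scalar curvature.
\end{theorem}

Let us describe the proofs. Theorem \ref{main1}(1) combines the differential inequality of Li and Zhang for $\l_3-\l_1$ with Gursky's method of modified scalar curvature \cite{Gur00}. The other inequalities come from divergence identities for the lowest eigenform of $W^+$. The identity behind part (3) mirrors the computations for the highest eigenform in \cite{LeB21,CD26}.

For Theorem \ref{main2}, we find a rigid arrangement of $O(N)$ elliptic curves in an abelian surface, in which some triples of curves miss being concurrent by about $2^{-N}$. We make them concurrent by a tiny non-holomorphic perturbation and resolve a branched cover. The resulting manifold carries a metric which is K\"ahler-Einstein up to an exponentially small error. Its geometry, and the inverse of its Einstein operator on invariant tensors, are bounded polynomially in $N$. Hence there is an Einstein metric nearby. If that metric were K\"ahler, its harmonic one-forms would realize the impossible concurrences.

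Several ingredients have a history. Such branched covers were studied by Hirzebruch \cite{Hir84}, and Vakil \cite{Vak06} used covers to transfer incidence equations to the deformation theory of surfaces. Ruberman and Starkston \cite{RS16} suggested branching along symplectic arrangements that have no complex realization. The perturbation of approximate Einstein metrics along a sequence of manifolds is the method of Anderson \cite{And06} and of Fine and Premoselli \cite{FP20}.

Section 2 contains the proofs of Theorems \ref{main1} and \ref{main3}. We build the approximate solutions in Section 3 and prove Theorem \ref{main2} in Section 4.

\section{The Integral Inequalities}

We begin with two propositions, which assume only that $\delta W^+=0$.

\begin{proposition}\label{prop spec}
Let $(M^4,g)$ be closed and oriented, with $\delta W^+=0$ and $W^+\not\equiv0$. Then the lowest eigenvalue of $-6\Delta+S+12\l_2$ is nonpositive.
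\end{proposition}

The second proposition concerns the open set $U=\{\l_1<\l_2\}$. There $\l_1$ is smooth and has an eigenform $\omega_1$ with $|\omega_1|^2=2$, which is smooth up to sign. At a given point, complete it to an orthogonal eigenbasis $\omega_k=g(J_k\cdot,\cdot)$ with $J_1J_2=J_3$, and write $\nabla\omega_1=a\otimes\omega_2-c\otimes\omega_3$. Identifying vectors with one-forms, we set
\begin{gather*}
m=-\l_1,\qquad \sigma=-\tfrac S6,\qquad p=\l_2-\l_1,\qquad q=\l_3-\l_1,\\
A=J_3a,\qquad B=J_2c,\qquad V=A+B,\qquad \mathcal E=p|A|^2+q|B|^2.
\end{gather*}
Note that $p+q=3m$. Both $V=-J_1\delta\omega_1$ and $\mathcal E=\frac12\langle(W^+-\l_1)\nabla\omega_1,\nabla\omega_1\rangle$ are smooth and globally defined on $U$, and $\mathcal E$ vanishes exactly where $\nabla\omega_1$ does.

\begin{proposition}\label{prop div}
Suppose that $\delta W^+=0$, and let $Z=\frac12\nabla m-\frac94mV$. On $U$ we have
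\begin{align}
\nabla m&=pA+qB,\label{grad}\\
\Delta m&=2\mathcal E-3\sigma m+6m^2-2|W^+|^2,\label{lap}\\
\dv(m^{2/3}V)&=\tfrac23m^{-1/3}\mathcal E-2m^{2/3}(\sigma-m),\label{div1}\\
\tfrac{S^2}{24}-|W^+|^2&=\dv Z+\tfrac32(\sigma-m)^2+\tfrac54\mathcal E+\tfrac94m\langle A,B\rangle.\label{div2}
\end{align}
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop spec}]
If $\delta W^+=0$ and $\hat g=f^{-2}g$, then by \cite[(9)]{LeB21},
\begin{equation}\label{Weitz}
\hat\Delta(f\hat W^+)=f\left(\tfrac{\hat S}2\hat W^+-6\hat W^+\circ\hat W^++2|\hat W^+|^2I\right).
\end{equation}
Suppose that the lowest eigenvalue is positive. Approximating $\l_2$ from below by a smooth function and taking a first eigenfunction, we get a smooth $u>0$ with $(-6\Delta+S+12\l_2)u>0$. For $f=1/u$, this says that $\hat S+12\hat\l_2>0$.

At a point where $f(\hat\l_3-\hat\l_1)$ attains its positive maximum, extend the two extreme eigenforms by radial parallel transport, as in \cite{LZ22}. Then \eqref{Weitz} gives the contradiction
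\[
0\geq f\left(\tfrac{\hat S}2(\hat\l_3-\hat\l_1)-6(\hat\l_3^2-\hat\l_1^2)\right)=\tfrac12f(\hat\l_3-\hat\l_1)(\hat S+12\hat\l_2)>0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop div}]
The first two formulas go back to \cite{Der83}. Differentiating $W^+\omega_1=\l_1\omega_1$ gives
\[
(\nabla_eW^+)\omega_1=e(\l_1)\omega_1-p\,a(e)\omega_2+q\,c(e)\omega_3 .
\]
Contract with $e$ and sum over an orthonormal frame. Since $\delta W^+=0$, we get $J_1\nabla\l_1=pJ_2a-qJ_3c$, which is \eqref{grad}. The same formula gives
\[
\Delta\l_1=\tfrac12(\Delta W^+)(\omega_1,\omega_1)+\sum_e(\nabla_eW^+)(\omega_1,\nabla_e\omega_1)=\tfrac12(\Delta W^+)(\omega_1,\omega_1)-2\mathcal E,
\]
so \eqref{lap} follows from \eqref{Weitz} with $f=1$.

The Hodge Laplacian on $\Lambda^+$ is $\nabla^*\nabla-2W^++\frac S3$. Apply this to $\phi\omega_1$, where $\phi$ has small support in $U$. Since $|d(\phi\omega_1)|=|\delta(\phi\omega_1)|=|\phi V-\nabla\phi|$, we obtain
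\[
2\int|\phi V-\nabla\phi|^2=\int2|\nabla\phi|^2+\phi^2\left(2|A|^2+2|B|^2-4\l_1+\tfrac23S\right).
\]
As $\phi$ is arbitrary, $\dv V=-2\langle A,B\rangle-2(\sigma-m)$. By \eqref{grad}, we also have $\langle\nabla m,V\rangle=\mathcal E+3m\langle A,B\rangle$. These two equations give \eqref{div1}, as well as
\[
\dv(mV)=\mathcal E+m\langle A,B\rangle-2m(\sigma-m).
\]
Combining the last equation with \eqref{lap} and $\frac{S^2}{24}=\frac32\sigma^2$ gives \eqref{div2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
Since $\l_2\geq0$, we have $U=\{m>0\}$ and $m\leq p\leq q\leq2m$. Hence
\[
2m|\langle A,B\rangle|\leq\mathcal E,\qquad |\nabla m|^2+|Z|^2\leq Cm\mathcal E .
\]
Let $\zeta_t=\zeta(m/t)$, where $\zeta$ is smooth, nondecreasing, zero on $[0,1]$, and one on $[2,\infty)$. Then $\int\zeta_t\Delta m\leq0$, so \eqref{lap} implies $\int_U\mathcal E<\infty$. Consequently,
\[
\left|\int\zeta_t\dv Z\right|\leq C\int_{\{t<m<2t\}}\mathcal E\longrightarrow0\quad\text{as }t\to0.
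\]
Multiply \eqref{div2} by $\zeta_t$, integrate, and let $t\to0$. Since $W^+=0$ outside $U$, we find
\[
\int_M\left(\tfrac{S^2}{24}-|W^+|^2\right)\geq\tfrac32\int_M(\sigma-m)^2+\tfrac18\int_U\mathcal E\geq0 .
\]
If the left side vanishes, then $m=\sigma$ on $M$, and $\nabla\omega_1=0$ and $\nabla m=0$ on $U$. By continuity of $m$, either $U=\emptyset$ or $U=M$. In the first case, $W^+=0$ and $S=0$. In the second, $S$ is a negative constant and $\omega_1$ is a K\"ahler form on $M$ or on a double cover. The converse is clear.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
K\"ahler-Einstein metrics give equality in each case, so we only need the inequalities and the forward implications.

(1) Let $u>0$ be a first eigenfunction of the operator in Proposition \ref{prop spec}. By Obata's theorem \cite{Oba71}, an Einstein metric other than the round sphere is, up to scale, the only Yamabe minimizer in its conformal class. Therefore
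\[
S\operatorname{Vol}(M)^{1/2}\|u\|_{L^4}^2\leq\int_M\left(6|\nabla u|^2+Su^2\right)\leq12\int_M\l_2^-u^2\leq12\|\l_2^-\|_{L^2}\|u\|_{L^4}^2 .
\]
This is the desired inequality. Equality forces $u$, and then $\l_2^-$, to be constant. Thus $\l_2\equiv-\frac S{12}$, and the theorem of Li and Zhang applies.

(2) Proposition \ref{prop spec} excludes $S>0$. Everything else follows from Theorem \ref{main3}.

(3) Here $U=M$, and \eqref{div1} gives $\int m^{2/3}(\sigma-m)=\frac13\int m^{-1/3}\mathcal E$. Hence $\sigma>0$. Since $(\sigma^{2/3}-m^{2/3})(\sigma-m)\geq0$, we obtain
\[
\sigma^{2/3}\int_M(\sigma-m)\geq\tfrac13\int_Mm^{-1/3}\mathcal E\geq0.
\]
If the left side vanishes, then $\omega_1$ is parallel.
\end{proof}

Corollary \ref{MY} follows from Theorem \ref{main3} and the formula
\[
8\pi^2(\chi-3\tau)=\int_M\left(\tfrac{S^2}{24}-|W^+|^2+3|W^-|^2\right)
\]
for Einstein metrics.

\section{The Approximate Solutions}

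Let $E=\C/\Z[i]$, and let $|x|$ denote the distance from $x\in E$ to $0$. For a large integer $N$, put $r=N^{-4}$ and $Q=2^N-1$. Constants $C$ never depend on $N$. The following proposition provides the arrangement.

\begin{proposition}\label{prop set}
For all large $N$ there is a set $P\subset E$ of $O(N)$ points, with $iP=P$, which has the following properties.
\begin{enumerate}
\item Distinct points of $P$ are at least $r$ apart, and $2a\neq0$ for $a\in P$.
\item For $a\in P^3$, either $|a_1+a_2+a_3|\geq r$, or $a_1+a_2+a_3$ is represented by a number $e(a)\in\C$ with $|e(a)|\leq1/Q$. We denote by $T$ the set of triples of the second kind.
\item Every $\xi:P\to\C$ with $\xi(ia)=i\xi(a)$ satisfies
\[
\max|\xi|\leq3\max\{|\xi(a_1)+\xi(a_2)+\xi(a_3)|:a\in T,\ e(a)=0\}.
\]
\item There is $a\in T$ with $e(a)\neq0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $b_1,b_2,b_3$ independently and uniformly in $\frac1Q\Z/\Z$, and put $b_4=\frac1Q-b_1-b_2-b_3$. Let
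\[
P_0=\{\pm2^kb_j:0\leq k<N,\ 1\leq j\leq4\}\cup\{\pm(b_1+b_2)\},\qquad P=P_0\cup iP_0 .
\]
There are $O(N^3)$ formal sums of one, two or three of the expressions listed in $P_0$. Each has the form
\[
\sum_{j=1}^4c_jb_j=\sum_{j=1}^3(c_j-c_4)b_j+\frac{c_4}Q,
\]
where $c_j-c_4$ is a signed sum of at most three powers of $2$. Since $2^N\equiv1$ modulo $Q$, multiplication by a suitable power of $2$ makes $c_j-c_4$ congruent to an integer of absolute value at most $3\cdot2^{2N/3}$. So if $c_j-c_4\not\equiv0$, its order in $\Z/Q$ is at least $Q/(3\cdot2^{2N/3})$. The sum then lies within $r$ of $0$ with probability at most $2r+O(2^{-N/3})$. For large $N$, we can therefore fix the $b_j$ so that none of these events occurs.

The remaining sums have $c_1\equiv c_2\equiv c_3\equiv c_4$, and they equal $c_4/Q$. None of them consists of a single term. If $c_4\not\equiv0$, then all four $b_j$ occur. The terms are then $\pm(b_1+b_2)$, a multiple of $b_3$, and a multiple of $b_4$, so $c_4\equiv c_1=\pm1$. This proves (1) and (2) for $P_0$, because $Q$ is odd. In a sum of at most three terms drawn from both $P_0$ and $iP_0$, the real or the imaginary part is a single term. Hence (1) and (2) hold for $P$.

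Let $\epsilon$ be the maximum on the right of (3). The set of points $2^kb_j$ is closed under doubling, and the triples $(b,b,-2b)$ give $2|\xi(b)|\leq|\xi(2b)|+\epsilon$ on it. Thus $|\xi|\leq\epsilon$ on this set. The triple $(b_1,b_2,-b_1-b_2)$ now gives (3), and the triple $(b_1+b_2,b_3,b_4)$ gives (4).
\end{proof}

\subsection*{The manifolds}
Let $\wp$ be the Weierstrass function of $E$, so that $\wp(ix)=-\wp(x)$. Let $\Sigma$ be the compact Riemann surface of
\[
w^4=\prod_{a\in P/\langle i\rangle}\left(\wp(x)^2-\wp(a)^2\right).
\]
The map $x:\Sigma\to E$ is a cyclic cover of degree four. It is totally ramified over $P$ and unramified elsewhere. Over $a\in P$ there is a local coordinate $u$ with $x=a+u^4$.

Fix a smooth cutoff function $\zeta$ which equals one on $[0,\frac18]$ and zero on $[\frac14,\infty)$. For $x\in E^3$ and $a\in T$, put $\zeta_a(x)=\zeta(|x-a|/r)$, and define
\[
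f=\sum_{a\in T}e(a)\zeta_a,\qquad Y=\{x\in E^3:x_1+x_2+x_3=f(x)\}.
\]
Every $C^k$ norm of $f$ is exponentially small in $N$. Hence $Y$ projects diffeomorphically onto the product of any two factors. Moreover, $Y\cap P^3=T$. Over the ball $|x-a|<r/8$, where $a\in T$, the preimage of $Y$ in $\Sigma^3$ is the cone
\[
u_1^4+u_2^4+u_3^4=0 .
\]
Blow up $\Sigma^3$ at the vertices of these cones, and let $X=X_N$ be the proper transform of the preimage of $Y$. We write $z_j:X\to\Sigma$ and $x_j:X\to E$ for the projections. The part $U_a$ of $X$ over $|x-a|<r/8$ is a smooth complex surface. It has a holomorphic map $p_a=[u_1:u_2:u_3]$ to the Fermat quartic $F$, which identifies its exceptional curve with $F$.

If $x\in Y$ is at distance at least $r/16$ from $T$, then some $x_j$ is at distance at least $r/30$ from $P$, by Proposition \ref{prop set}(2). It follows that $X$ is a closed smooth four-manifold. After a permutation of the indices, each point has a chart $(t_1,t_2)$ of one of two kinds.
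\begin{itemize}
\item[(a)] The function $x_3$ stays at distance at least $r/40$ from $P$. For each $j=1,2$, either $x_j=a_j+t_j^4$ with $a_j\in P$, or $x_j$ avoids $P$ and $x_j-t_j$ is constant.
\item[(b)] The chart lies in some $U_a$, with $t_1=u_1$, $t_2=u_2/u_1$ and $\frac12\leq|u_3/u_1|\leq2$. Thus $x_1=a_1+t_1^4$ and $x_2=a_2+t_1^4t_2^4$.
\end{itemize}
We fix at most $N^C$ such charts. Each is a product of two discs with radii in $[N^{-C},1]$, and the concentric products of half the size still cover $X$. We arrange that each disc is either centered at $0$ or at distance at least $N^{-C}$ from $0$.

The deck group $G=(\Z/4)^3$, the permutations of the factors, and the map $\nu$ given by $(x,w)\mapsto(ix,w)$ on all three factors generate a finite group $\Gamma$ acting on $X$. The quotient $X/G$ maps onto $Y$ with connected fibers, and each exceptional curve is connected and $G$-invariant. Hence $X$ is connected.

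For $a\in P$, let $D_{j,a}=\{x_j=a\}\subset X$, and let $D$ be the union of these sets. Each $D_{j,a}$ is a union of closed embedded surfaces, which we call its branches. They appear in the charts as coordinate axes, and $dx_j=0$ at all their points. Each branch is fixed by an element of $G$ which rotates its normal planes through a right angle. Finally, $D_{j,a}/G$ is connected, since it maps onto the torus $Y\cap\{x_j=a\}$ with connected fibers.

\subsection*{Moderate and negligible quantities}
From now on $N\to\infty$, possibly along a subsequence. A sequence of numbers is \emph{moderate} if it is $O(N^C)$ for some $C$, and \emph{negligible} if it is $O(N^{-C})$ for every $C$. A sequence of tensors is moderate, or negligible, if for each $k$ the maximum of its $C^k$ norms in the charts is so. A moderate metric is also required to have a moderate inverse. We write $\alpha\approx\beta$ when $\alpha-\beta$ is negligible.

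The transition maps are moderate. For a moderate metric we will use the following facts freely.
\begin{itemize}
\item Sobolev and Schauder estimates hold with moderate constants, as one sees by rescaling balls of radius $N^{-C}$. The volume is moderate. So is the Poincar\'e constant, since any two charts are joined by a chain of at most $N^C$ charts whose successive overlaps contain balls of radius $N^{-C}$.
\item By interpolation, a moderate tensor with negligible $L^2$ norm is negligible. In particular, a moderate tensor is negligible if, for every fixed $K$, its supremum outside the $N^{-K}$-neighborhood of $D$ is negligible.
\end{itemize}

Let $\eta$ and $\eta_F$ be the area forms of the metrics of curvature $-1$ on $\Sigma$ and $F$. By the Ahlfors-Schwarz lemma, $\eta$ is at most the Poincar\'e metric of any coordinate disc. For each $a\in P$, it is also at least the pullback under $x-a$ of the fixed hyperbolic metric on $E$ with one cone point of angle $\frac\pi2$ at $0$. These bounds and Liouville's equation show that $\eta$ is moderate. For a sufficiently large fixed $C$, the standard blow-up form
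\[
\kappa\Big(\sum_jz_j^*\eta+N^{-C}\sum_{a\in T}i\partial\db\left(\zeta_a\log|u|^2\right)\Big)
\]
is K\"ahler on the blow-up of $\Sigma^3$. Here $\kappa$ is a power of $N$, to be chosen shortly. Let $\theta$ be the restriction of this form to $X$. Polar decomposition of $\theta$ with respect to the induced metric gives a $\Gamma$-invariant almost complex structure $J$ compatible with $\theta$.

In a chart of kind (b), $X$ is a complex submanifold. In a chart of kind (a), it is a graph which differs negligibly from the holomorphic graph $x_3=-x_1-x_2$. So $\theta$ is moderate, and in every chart $J\approx J_0$, where $J_0$ is the standard complex structure of the coordinates.

Call a moderate positive $(1,1)$-form on $(X,J)$ \emph{approximately K\"ahler} if in each chart it differs negligibly from a $J_0$-K\"ahler form. The form $\theta$ is an example. For such a form, the operators $\db$, $\db^*$, $\nabla$ and the curvature have coefficients negligibly close to those of the local K\"ahler structures. Hence the local identities of K\"ahler geometry hold on moderate tensors up to negligible errors. On functions we set $i\partial\db\phi=-\frac12\left(d(d\phi\circ J)\right)^{1,1}$, which is nonpositive at a maximum of $\phi$.

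Let $\rho$ be the $(1,1)$-form corresponding to the $J$-invariant part of the Ricci tensor of $\theta$. It does not depend on $\kappa$, so we may choose $\kappa$ such that $\theta+\rho\geq\frac12\theta$. By the definition of $\theta$, we have, up to negligible errors,
\begin{equation}\label{dom}
\theta\leq2\kappa\sum_jz_j^*\eta\ \text{ outside }\bigcup_aU_a,\qquad
\theta\leq\kappa\Big(\sum_jz_j^*\eta+p_a^*\eta_F\Big)\ \text{ on }U_a .
\end{equation}

\begin{proposition}\label{prop approx}
There is a $\Gamma$-invariant approximately K\"ahler form $\omega$ on $(X,J)$ whose metric $g$ satisfies $\Ric(g)\approx-g$.
\end{proposition}

\begin{proof}
As in the work of Wu and Yau \cite{WY16}, we use a continuity path on which the Ricci curvature is bounded below, and we control it by the Schwarz lemma. For $s\in[0,1]$, consider
\begin{equation}\label{MA}
\omega^2=e^\phi\theta^2,\qquad\omega=s\theta-(1-s)\rho+i\partial\db\phi>0 .
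\end{equation}
Call a smooth solution $K$-bounded if $\omega\geq N^{-K}\theta$ and $\|\phi\|_{C^6}\leq N^K$. We claim that there are constants $C_k$, independent of $K$ and $s$, such that for $N\geq N_0(K)$ every $K$-bounded solution satisfies
\begin{equation}\label{claim}
\omega\geq N^{-C_0}\theta,\qquad\|\phi\|_{C^k}\leq N^{C_k}\quad\text{for all }k .
\end{equation}

In a chart, take a $J_0$-K\"ahler form $\theta'\approx\theta$ with Ricci form $\rho'$. Define the K\"ahler form $\omega'$ by the second formula in \eqref{MA}, using $\theta'$, $\rho'$ and $J_0$. For fixed $K$, the difference $\omega'-\omega$ is negligible in $C^4$, uniformly over all $K$-bounded solutions. Thus, up to an error negligible in $C^2$,
\begin{equation}\label{twist}
\Ric(\omega')=-\omega'+s(\theta'+\rho')\geq-\omega'.
\end{equation}
The differential inequalities below involve at most three derivatives of the metric. They are computed for $\omega'$, and so they hold for $\omega$ with negligible errors. Only $N_0$ depends on $K$. We write $\Delta=\tr_\omega i\partial\db$.

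\emph{Step 1: the volume form.} At a maximum of $\phi$ we have $\omega\leq s\theta-(1-s)\rho\leq\theta$. Hence $\phi\leq0$ and $\omega^2\leq\theta^2$ on $X$.

\emph{Step 2: the metric.} Let $v$ be $\tr_\omega z_j^*\eta$ on $X$, or $\tr_\omega p_a^*\eta_F$ on $U_a$. By \eqref{twist} and the Chern-Lu inequality,
\[
\Delta\log v\geq v-1-o(1)\quad\text{where }v\geq1 .
\]
So $v\leq2$ at any interior maximum. This gives $\tr_\omega z_j^*\eta\leq2$ on $X$. By \eqref{dom}, $\tr_\omega\theta\leq N^C$ outside the sets $U_a$. Therefore $\tr_\omega p_a^*\eta_F\leq N^C$ on $\partial U_a$, and hence on $U_a$. By \eqref{dom} again, $\tr_\omega\theta\leq N^C$ everywhere. Together with Step 1, this yields
\[
N^{-C}\theta\leq\omega\leq N^C\theta,\qquad|\phi|\leq C\log N .
\]

\emph{Step 3: derivatives.} Let $\Psi=\nabla^\omega-\nabla^\theta$. Calabi's computation (see \cite{Yau78,PSS07}) gives, for K\"ahler metrics,
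\[
\Delta|\Psi|^2\geq-C|\Ric(\omega)||\Psi|^2-C\left(|\nabla^\omega\Rm(\theta)|+|\nabla^\omega\Ric(\omega)|\right)|\Psi|,
\]
with norms taken with respect to $\omega$. Substitute \eqref{twist}, $\nabla^\omega\omega=0$ and $\nabla^\omega=\nabla^\theta+\Psi$. With Step 2 and the standard formula for $\Delta\tr_\theta\omega$, we obtain
\[
\Delta|\Psi|^2\geq-\Lambda|\Psi|^2-\Lambda,\qquad\Delta\tr_\theta\omega\geq\Lambda^{-1}|\Psi|^2-\Lambda,\qquad\Lambda=N^C .
\]
The maximum principle for $|\Psi|^2+\Lambda(\Lambda+1)\tr_\theta\omega$ now gives $\|\omega\|_{C^1}\leq N^C$. Schauder estimates for $\tr_\theta i\partial\db$ then give $\|\phi\|_{C^{2,1/2}}\leq N^C$. Differentiating the exact equation \eqref{MA} and applying Schauder estimates repeatedly proves \eqref{claim}.

Now fix $K>\max\{C_0,C_6\}$. Consider the set of $s$ for which \eqref{MA} has a $\Gamma$-invariant $K$-bounded solution. It contains $s=1$, where $\phi=0$, and it is closed by \eqref{claim}. It is open by \eqref{claim} and the implicit function theorem, since the linearization $\Delta-1$ is invertible. The solution at $s=0$ has the required properties, by \eqref{claim} and \eqref{twist}.
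\end{proof}

\section{The Non-K\"ahler Examples}

We equip $X$ with the metric $g$ of Proposition \ref{prop approx}. Theorem \ref{main2} rests on three propositions, which transfer the rigidity of the set $P$ to the Einstein operator $L=\nabla^*\nabla-2\mathring R$ on symmetric two-tensors. Our sign convention is $\mathring Rg=\Ric$.

\begin{proposition}\label{prop scalar}
Let $\alpha$ be a moderate $G$-invariant $(0,1)$-form with $\nu^*\alpha=i\alpha$ and $\db\alpha\approx0$. Let $\xi$ be the solution of $d^*d\xi=2d^*\alpha$ with mean zero. Then $\xi$ is moderate and $\db\xi\approx\alpha$.
\end{proposition}

\begin{proposition}\label{prop rigid}
Let $\mu$ be a moderate $\Gamma$-invariant $(0,1)$-form with values in $T^{1,0}X$. If $\db\mu\approx0$, then $\mu\approx\db v$ for a moderate section $v$ of $T^{1,0}X$.
\end{proposition}

\begin{proposition}\label{prop gap}
There is $C$ such that, for large $N$, every eigenvalue of $L$ on $\Gamma$-invariant tensors has absolute value at least $N^{-C}$.
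\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop scalar}]
The Poincar\'e and Schauder estimates show that $\xi$ is moderate. The form $\beta=\alpha-\db\xi$ has the same symmetries as $\alpha$, and it satisfies $\db\beta\approx0$ and $\db^*\beta\approx0$. The K\"ahler identity $\Delta_d=2\Delta_{\db}$ therefore gives $d\beta\approx0$.

Let $\Pi=(x_1,x_2):X\to E^2$. We claim that
\begin{equation}\label{test}
\int_X\beta\wedge\Pi^*\psi\approx0
\end{equation}
for every three-form $\psi$ on the flat torus $E^2$ whose $C^k$ norms are moderate. The Hodge decomposition of its $(2,1)$-part is $\psi_0+\db\gamma_1+\db^*\gamma_2$, where $\psi_0$ is constant. Here $\gamma_1$ has type $(2,0)$, so $\db\gamma_1=d\gamma_1$. Also $\gamma_2$ has top degree, so the K\"ahler identities give $\db^*\gamma_2=\partial\gamma_3$ for a $(1,1)$-form $\gamma_3$. Thus
\[
\psi=\psi_0+d\gamma+\psi',
\]
where $\gamma$ and $\psi'$ are moderate and $\psi'$ has type $(1,2)$. The contribution of $d\gamma$ to \eqref{test} is negligible by Stokes' theorem. That of $\psi'$ is negligible by type, since $\db x_j\approx0$. The contribution of $\psi_0$ vanishes, because $\nu$ preserves the orientation and multiplies both $\beta$ and $\Pi^*\psi_0$ by $i$. This proves \eqref{test}.

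Fix $K$. Let $\zeta_K\geq0$ be a moderate $G$-invariant cutoff which equals one outside the $N^{-K}$-neighborhood of $D$ and vanishes on the $N^{-K'}$-neighborhood, for some $K'$. Away from $D$, the map $\Pi$ is an unbranched $G$-cover of its image, and its local inverses are moderate over the support of $\zeta_K$. Hence $\zeta_K\,{*\bar\beta}=\Pi^*\psi$ for a moderate $\psi$. By \eqref{test}, $\int\zeta_K|\beta|^2\approx0$. Since $K$ is arbitrary, $\beta\approx0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop rigid}]
Apply Proposition \ref{prop scalar} to the forms $dx_j(\mu)$. We get moderate $G$-invariant functions $\xi_j$ with
\[
\db\xi_j\approx dx_j(\mu),\qquad\nu^*\xi_j=i\xi_j,\qquad\xi_1+\xi_2+\xi_3\approx0 .
\]
The last relation holds because $\sum dx_j=df\approx0$. The permutations in $\Gamma$ permute the $\xi_j$.

\emph{Step 1: $\xi_j$ is negligible on $D_{j,a}$.} Each branch of $D_{j,a}$ is a closed $J$-holomorphic curve, being a component of the fixed set of an element of $G$. On it $dx_j=0$, so $\db\xi_j\approx0$. On a closed Riemann surface, $\int|d\xi_j|^2=2\int|\db\xi_j|^2$. Hence $d\xi_j$ is negligible along each branch.

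The space $D_{j,a}/G$ is connected and is covered by at most $N^C$ coordinate discs. So $\xi_j$ differs negligibly on $D_{j,a}$ from its mean value there. By symmetry, this mean is a number $\xi(a)$ independent of $j$, and $\xi(ia)=i\xi(a)$. Evaluating $\sum\xi_j$ on the exceptional curves gives
\[
\xi(a_1)+\xi(a_2)+\xi(a_3)\approx0\qquad\text{for }a\in T.
\]
Proposition \ref{prop set}(3) now shows that $\max_P|\xi|$ is negligible.

\emph{Step 2: local solutions.} Work in one chart, shrinking it slightly when needed. The homotopy formula for $\db$ on a convex domain, with its interior estimates, has two consequences. A moderate $(0,1)$-form with negligible $\db$ differs negligibly from $\db$ of a moderate function. A moderate function with negligible $\db$ differs negligibly from a holomorphic one. So there are a moderate vector field $v_0$ and moderate $J_0$-holomorphic functions $y_1,y_2$ with
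\[
\db v_0\approx\mu,\qquad y_j\approx\xi_j-dx_j(v_0).
\]
Whenever the axis $t_k=0$ belongs to $D$, the rotation $t_k\mapsto it_k$ is induced by an element of $G$. By averaging, we make $v_0$ and the $y_j$ invariant under these rotations.

By Step 1, $y_j$ is negligible on each axis contained in $D_{j,a_j}$. Subtracting its restrictions to these axes in turn, we may assume that it vanishes on them. By invariance, it then vanishes there to fourth order. In a chart of kind (b), Cauchy's estimates thus give $y_j=(x_j-a_j)k_j$, with $k_j$ holomorphic and moderate. We put
\[
v_1=\tfrac14k_1t_1\partial_{t_1}+\tfrac14(k_2-k_1)t_2\partial_{t_2}.
\]
In a chart of kind (a), we put $v_1=\sum_{j=1}^2y_j(\partial x_j/\partial t_j)^{-1}\partial_{t_j}$. In both cases $v_1$ is holomorphic and moderate, and $dx_j(v_1)=y_j$ for $j=1,2$. So $v=v_0+v_1$ satisfies
\begin{equation}\label{local}
\db v\approx\mu,\qquad dx_j(v)\approx\xi_j\quad(j=1,2,3),
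\end{equation}
where the case $j=3$ follows from the other two.

\emph{Step 3: patching.} For each fixed $K$, the forms $dx_1,dx_2$ determine a vector of type $(1,0)$ with moderate bounds outside the $N^{-K}$-neighborhood of $D$. Thus two moderate solutions of \eqref{local} differ negligibly there, and hence on all of their overlap. A moderate partition of unity produces the required global $v$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop gap}]
Otherwise, along a subsequence, there are $\Gamma$-invariant eigentensors $h$ with $\|h\|_{L^2}=1$ and negligible eigenvalues. They are moderate by elliptic estimates, so $Lh\approx0$. The $J$-invariant part of $h$ corresponds to a $(1,1)$-form $\psi$. The anti-invariant part corresponds to a $T^{1,0}X$-valued $(0,1)$-form $\mu$.

We use Koiso's formulas \cite{Koi83} (see also \cite[12.92--12.93]{Bes87}). For a K\"ahler metric with $\Ric=-g$, the operator $L$ preserves this splitting, and it acts as $\Delta_d+2$ on $\psi$ and as $2\Delta_{\db}$ on $\mu$. Here $\Delta_d$ and $\Delta_{\db}$ are the nonnegative Hodge Laplacians. For a general K\"ahler metric, these local identities hold up to contractions of $\Ric+g$ with $h$. In our situation they give $(\Delta_d+2)\psi\approx0$ and $\Delta_{\db}\mu\approx0$. Hence
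\[
\psi\approx0,\qquad\db\mu\approx0,\qquad\db^*\mu\approx0 .
\]
By Proposition \ref{prop rigid},
\[
\|\mu\|_{L^2}^2\approx(\db v,\mu)_{L^2}=(v,\db^*\mu)_{L^2}\approx0 .
\]
This contradicts $\|h\|_{L^2}=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
\emph{Step 1: the Einstein metric.} We use the Bianchi gauge, as in \cite{Biq00,And06}. Let $B_g=\delta_g+\frac12d\tr_g$, and consider the map
\[
\mathcal F(h)=\Ric(g+h)+(g+h)+\delta^*_{g+h}B_gh
\]
from $\Gamma$-invariant symmetric tensors of class $C^{2,1/2}$ to those of class $C^{0,1/2}$. We have $\mathcal F(0)\approx0$. The derivative at $0$ differs from $\frac12L$ by a negligible term of order zero. By Proposition \ref{prop gap} and Schauder estimates, its inverse has moderate norm. On a ball of radius $N^{-C}$, the second derivative of $\mathcal F$ is bounded by $N^C$. So for large $N$, the contraction mapping theorem gives a zero $h$ of $\mathcal F$ with negligible $C^{2,1/2}$ norm.

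The metric $\tilde g=g+h$ is $\Gamma$-invariant, is smooth by elliptic regularity, and has negative Ricci curvature. Applying $B_{\tilde g}$ to $\mathcal F(h)=0$ gives $(\nabla^*\nabla-\Ric)B_gh=0$ with respect to $\tilde g$. Hence $B_gh=0$, and $\Ric(\tilde g)=-\tilde g$.

In each chart, $\tilde g$ is negligibly close in $C^2$ to a moderate K\"ahler metric. Therefore the eigenvalues of its self-dual Weyl tensor differ negligibly from $\frac S6,-\frac S{12},-\frac S{12}$, where $S=-4$. Since the volume is moderate, $\int(\frac{S^2}{24}-|W^+|^2)$ is negligible too. By Theorem \ref{main1}(2), this integral is positive once we know that $\tilde g$ has no K\"ahler cover.

\emph{Step 2: the metric is not K\"ahler.} Suppose that some cover of $(X,\tilde g)$ is K\"ahler. Since $S\neq0$, its K\"ahler form spans the simple eigenline of $W^+$ or of $W^-$. So the complex structure $\tilde J$ is defined on $X$ up to sign, and $\Gamma$ preserves it up to sign.

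A rotation through a right angle which fixes the plane of $e_1,e_2$ preserves only one line in $\Lambda^\pm$, namely that of $e_1\wedge e_2\pm e_3\wedge e_4$. Hence all the branches of the sets $D_{j,a}$ are $\tilde J$-complex curves.

Let $\xi_j:X\to\C$ be the function of mean zero for which $dx_j+d\xi_j$ is $\tilde g$-harmonic. By uniqueness, the $\xi_j$ are $G$-invariant, are permuted by the permutations in $\Gamma$, and satisfy $\nu^*\xi_j=i\xi_j$. On a closed K\"ahler manifold, a harmonic one-form is the sum of a holomorphic and an antiholomorphic form, so it restricts to a harmonic form on every complex curve. We apply this on $X$ or on a double cover. Since $dx_j$ vanishes on $D_{j,a}$, the function $\xi_j$ is harmonic on each branch, and hence constant there. As $D_{j,a}/G$ is connected, $\xi_j$ equals a constant $\xi(a)$ on $D_{j,a}$. This constant is independent of $j$, and $\xi(ia)=i\xi(a)$.

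The form $\sum_j(dx_j+d\xi_j)=d(f+\sum_j\xi_j)$ is harmonic and exact. So $f+\sum_j\xi_j$ is constant, and it is zero because $\nu^*$ multiplies it by $i$. On the exceptional curve over $a\in T$ we have $f=e(a)$. Therefore
\[
\xi(a_1)+\xi(a_2)+\xi(a_3)=-e(a)\qquad\text{for all }a\in T .
\]
By Proposition \ref{prop set}(3), the triples with $e(a)=0$ force $\xi\equiv0$. Then $e\equiv0$ on $T$, which contradicts Proposition \ref{prop set}(4). Thus $(X_N,\tilde g)$ has all the required properties when $N$ is large.
\end{proof}

Corollary \ref{sharp} follows by taking $\varepsilon$ small in Theorem \ref{main2}.

\end{document}
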